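\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathtools}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\Re}{{\sf Re}\,}
\renewcommand{\Im}{{\sf Im}\,}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\interior}{int}

\numberwithin{equation}{section}

\title{Non-recurrent Fatou components of dissipative H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

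\begin{document}

\begin{abstract}
Lyubich and Peters classified the periodic Fatou components of a H\'enon map of degree $d$ and Jacobian $\delta$ when $|\delta|<d^{-2}$. We obtain the classification for all $|\delta|<1$ when the map is real and the component meets $\R^2$. For complex maps we classify the invariant components whenever $|\Log\delta|\geq 2\log d$. The proofs show that any other component would accumulate on an open piece of the strong stable manifold of a periodic point.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The classification of periodic Fatou components is one of the foundations of the iteration theory of rational maps. In two variables the analogous problem was taken up by Bedford and Smillie \cite{BS2} for the polynomial automorphisms of $\C^2$, and it is still not completely solved. We begin with the terminology and the known results.

A {\sl H\'enon map} is a polynomial automorphism $f$ of $\C^2$ which is conjugate to a composition of maps $(x,y)\mapsto (P(x)-ay,x)$, with $a\neq 0$ and $\deg P\geq 2$. Its {\sl degree} $d$ is the product of the degrees of the polynomials $P$. Its Jacobian $\delta$ is constant, and $f$ is {\sl dissipative} if $|\delta|<1$. Let $K^+$ be the set of points with bounded forward orbit. By a {\sl Fatou component} we mean a connected component of $\interior K^+$. Following \cite{LP2}, an invariant Fatou component $\Omega$ is called {\sl ordinary} if it is one of the following:
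\begin{enumerate}
\item an {\sl attracting basin}: all orbits converge to an attracting fixed point in $\Omega$;
\item a {\sl rotation basin}: all orbits converge to an invariant disc or annulus, properly embedded in $\Omega$, on which $f$ is conjugate to an irrational rotation;
\item a {\sl parabolic basin}: all orbits converge to a fixed point in $\partial\Omega$ which has $1$ as an eigenvalue.
\end{enumerate}
A component of period $k$ is ordinary if it is ordinary for $f^k$. It is {\sl recurrent} if some orbit has an accumulation point in it. The recurrent case was settled in \cite{BS2}, see also \cite{FS}.

\begin{theorem}[Bedford--Smillie]\label{thm:BS}
A recurrent periodic Fatou component of a dissipative H\'enon map is an attracting basin or a rotation basin.
\end{theorem}

Non-recurrent components were studied by Jupiter and Lilov \cite{JL}, and in 2014 the following result was proved in \cite{LP}.

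\begin{theorem}[Lyubich--Peters]\label{thm:LP}
If $|\delta|<d^{-2}$, then every periodic Fatou component of $f$ is ordinary.
\end{theorem}

The bound $d^{-2}$ comes from Wiman's theorem on subharmonic functions of order less than $1/2$, a tool also used by Dujardin and Lyubich \cite{DL}. Whether it can be removed is the content of \cite[Question 5]{B}.

\begin{question}\label{q:main}
Let $f$ be any dissipative H\'enon map. Must a non-recurrent periodic Fatou component of $f$ be a parabolic basin?
\end{question}

Since then Berger and Biebler \cite{BB} have constructed wandering components, and Krikorian \cite{Kr} has constructed attracting Herman rings. For non-recurrent periodic components, Theorem \ref{thm:LP} has remained the reference result, see the recent account in \cite{BT}.

Our first result answers Question \ref{q:main} in the real setting, for every degree, period and Jacobian.

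\begin{theorem}\label{thm:real}
Let $f$ be a dissipative H\'enon map with real coefficients. Then every periodic Fatou component which is invariant under complex conjugation is ordinary. A periodic Fatou component which meets $\R^2$ is the attracting basin or a parabolic basin of a real periodic point.
\end{theorem}

For complex maps, notice that the hypothesis of Theorem \ref{thm:LP} reads $|\Re\Log\delta|>2\log d$, where $\Log$ is the principal logarithm. We show that the imaginary part can be used as well.

\begin{theorem}\label{thm:jac}
Let $f$ be a dissipative H\'enon map such that
$$|\Log\delta|\geq 2\log d.$$
Then every invariant Fatou component of $f$ is ordinary.
\end{theorem}

This covers all dissipative quadratic maps with $\Re\delta\leq 0$, and all dissipative maps of degree at most $4$ with $\delta<0$. Applied to the iterates of $f$, it gives Theorem \ref{thm:LP} together with the limit case $|\delta|=d^{-2}$. We do not answer Question \ref{q:main} in full: if $|\Log(\delta^k)|<2k\log d$, the components of period $k$ outside the scope of Theorem \ref{thm:real} are not classified here.

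Both theorems are deduced from a result of Poincar\'e--Bendixson type, which holds for all dissipative maps. A {\sl limit map} on an invariant Fatou component $\Omega$ is the locally uniform limit on $\Omega$ of a sequence $(f^{n_k})$ with $n_k\to\infty$. We denote by $W^{ss}(p)$ the strong stable manifold of a fixed point $p$.

\begin{theorem}\label{thm:structure}
Let $f$ be a dissipative H\'enon map, and let $\Omega$ be an invariant Fatou component which is not ordinary. Then there exist a fixed point $p\in\partial\Omega$ and non-constant limit maps $h_+$ and $h_-$ such that
\begin{enumerate}
\item $h_+(\Omega)\subset W^{ss}(p)$,
\item $f^{-n}\circ h_-\to p$ locally uniformly on $\Omega$,
\item $p$ is a saddle, or has $1$ as an eigenvalue.
\end{enumerate}
\end{theorem}

The idea is that a disc whose iterates are bounded and shrink slowly must attract a whole neighborhood, because the Jacobian is exponentially small. The image of a limit map lies in $\partial\Omega$, so its iterates have to shrink quickly, and this can only happen along a strong stable manifold.

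The paper is organized as follows. Section \ref{sec:discs} contains the criterion for slowly shrinking discs. In Section \ref{sec:limit} we apply it to limit maps and obtain Theorem \ref{thm:structure}. Theorem \ref{thm:jac} is proved in Section \ref{sec:mult} by an inequality of Yoccoz type, and Theorem \ref{thm:real} is proved in Section \ref{sec:real} by an area argument and Brouwer theory.

\section{Holomorphic discs with bounded orbit}\label{sec:discs}

From now on $f$ is a dissipative H\'enon map. Let $K^-$ be the set of points with bounded backward orbit, and set $K\coloneqq K^+\cap K^-$ and $J^+\coloneqq\partial K^+$. We use the following basic facts from \cite{FM,BS1}.
\begin{enumerate}
\item The set $K$ is compact. The iterates of $f$ are locally uniformly bounded on $K^+$, and all accumulation points of a forward orbit in $K^+$ belong to $K$.
\item There are continuous plurisubharmonic functions $G^\pm\geq 0$ on $\C^2$, with zero sets $K^\pm$, such that $G^\pm\circ f^{\pm1}=d\,G^\pm$.
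\item Each iterate of $f$ has finitely many fixed points.
\end{enumerate}
The letters $C$ and $c$ denote positive constants which may change from line to line.

\begin{proposition}\label{prop:slow}
Let $\varphi\colon\D\to K$ be holomorphic, and set $\varphi_n\coloneqq f^n\circ\varphi$. Assume that there exist $\rho<1$ and $A,c>0$ such that
$$\max_{|t|\leq\rho}\|\varphi_n'(t)\|\geq c\,n^{-A}\qquad\text{for all } n\geq1.$$
Then $\varphi(0)\in\interior K^+$.
\end{proposition}

\begin{proof}
After shrinking the disc slightly we may assume that $\|\varphi_n'\|\leq C_0$ on $\D$ for all $n$. Choose $\kappa$ and $\varepsilon>0$ such that
$$\kappa^2<|\delta|<|\delta|e^{2\varepsilon}<\kappa.$$

{\sl Step 1.} We find $r\in(0,\rho)$ such that
\begin{equation}\label{eq:circle}
\|\varphi_n'(t)\|\geq c\,e^{-\varepsilon n}\qquad\text{for all } n\geq 0 \text{ and } |t|=r.
\end{equation}
For $n\geq2$, one of the two components $g_n$ of $\varphi_n'/C_0$ satisfies $\max_{|t|\leq\rho}|g_n|\geq n^{-C}$. Fix $\rho_1\in(\rho,1)$, and let $a_1,\dots,a_N$ be the zeros of $g_n$ in $\{|t|<\rho_1\}$. By Jensen's formula $N\leq C\log n$. Dividing $g_n$ by the corresponding Blaschke product of this disc and applying Harnack's inequality, we get
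$$|g_n(t)|\geq n^{-C}\prod_{j=1}^N|t-a_j|\qquad\text{for } |t|\leq\rho.$$
Hence $|g_n|\geq\exp(-C\log^2n)$ on the circle of radius $r$, unless $r$ is within $n^{-3}$ of some $|a_j|$. The exceptional radii have measure at most $2Nn^{-3}$, which is summable in $n$. By the Borel--Cantelli lemma almost every $r$ is exceptional for only finitely many $n$. For almost every $r$ the derivative $\varphi'$ has no zero on the circle, and then neither has any $\varphi_n'$. This gives \eqref{eq:circle}.

{\sl Step 2.} We construct a stable curve through each point $\varphi(t)$ with $|t|=r$, by Perron's method. Set $x_n\coloneqq\varphi_n(t)$ and $v_n\coloneqq\varphi_n'(t)$, and let $w_n$ be the vector orthogonal to $v_n$ with $\det(v_n,w_n)=1$. Then $\|w_n\|\leq Ce^{\varepsilon n}$, and
$$Df(x_n)v_n=v_{n+1},\qquad Df(x_n)w_n=\delta w_{n+1}+\beta_nv_{n+1},\qquad|\beta_n|\leq Ce^{2\varepsilon n}.$$
Set $R_n(e)\coloneqq f(x_n+e)-f(x_n)-Df(x_n)e$, and consider the Banach space of sequences $e=(e_n)_{n\geq0}$ in $\C^2$ with the norm $\|e\|_\kappa\coloneqq\sup_n\kappa^{-n}\|e_n\|$. For $q\in\C$ and $\|e\|_\kappa\leq1$ define $T_q(e)_n\coloneqq p_nv_n+q_nw_n$, where
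\begin{align*}
q_n&\coloneqq\delta^nq+\sum_{j<n}\delta^{n-1-j}\det\big(v_{j+1},R_j(e_j)\big),\\
p_n&\coloneqq-\sum_{j\geq n}\Big(\beta_jq_j+\det\big(R_j(e_j),w_{j+1}\big)\Big).
\end{align*}
If $T_q(e)=e$, then $e_{n+1}=Df(x_n)e_n+R_n(e_n)$, that is, $(x_n+e_n)$ is an orbit of $f$.

Since $\|R_j(e_j)\|\leq C\kappa^{2j}\|e\|_\kappa^2$ and $\kappa^2<|\delta|$, we have $|q_n|\leq C|\delta|^n(|q|+\|e\|_\kappa^2)$, and thus
$$\|T_q(e)_n\|\leq C\big(|\delta|e^{2\varepsilon}\big)^n\big(|q|+\|e\|_\kappa^2\big).$$
In the same way, $T_q$ has Lipschitz constant at most $C\eta$ on the ball of radius $\eta\leq 1$. The constants do not depend on $t$, and $T_q$ depends continuously on $t$ because $|\delta|e^{2\varepsilon}<\kappa$. So for small $q$ the map $T_q$ has a unique small fixed point $e$, which is holomorphic in $q$ and continuous in $t$. Its first term $E(t,q)\coloneqq e_0$ satisfies
$$E(t,0)=0,\qquad\partial_qE(t,0)\in w_0+\C v_0,\qquad\varphi(t)+E(t,q)\in K^+.$$

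{\sl Step 3.} For $|t|=r$, the holomorphic map
$$(\tau,q)\mapsto\varphi(t+\tau)-\varphi(t)-E(t,q)$$
vanishes at the origin, has Jacobian $-1$ there, and depends continuously on $t$. By the inverse function theorem, for every sufficiently small $a\in\C^2$ there is a small continuous function $\tau(t)$ such that $\varphi(t+\tau(t))+a\in K^+$ for all $|t|=r$. The subharmonic function $G^+(\varphi(\cdot)+a)$ thus vanishes on a closed curve which winds once around $0$. By the maximum principle it vanishes at $0$. Hence $\varphi(0)+a\in K^+$ for all small $a$.
\end{proof}

A fixed point $p\in J^+$ is not attracting, so its eigenvalues $\lambda,\mu$ satisfy $|\mu|<1\leq|\lambda|$. Its {\sl strong stable manifold} $W^{ss}(p)$ is the set of points whose orbit converges to $p$ exponentially fast. It is the image of an injective holomorphic immersion $\psi\colon\C\to\C^2$ such that $f(\psi(t))=\psi(\mu t)$.

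\begin{definition}
Local holomorphic coordinates $(u,s)$ centered at $p$ are {\sl adapted} if $Df(p)={\rm diag}(\lambda,\mu)$ and $\{u=0\}$ is the local strong stable manifold. Given a small closed bidisc $\U=\{|u|\leq r,\,|s|\leq r\}$ in such coordinates, we denote by $C_p$ the set of points $y$ such that $f^{-n}(y)\in\U$ for all $n\geq0$.
\end{definition}

In adapted coordinates we have
\begin{equation}\label{eq:u}
u\circ f=\lambda u\,\big(1+O(|u|+|s|)\big).
\end{equation}

\begin{remark}\label{rem:cone}
For small $r$ the derivative of $f^{-1}$ on $\U$ is close to ${\rm diag}(\lambda^{-1},\mu^{-1})$. Hence there are constants $1<L_1<L_2$ with the following properties. First, $|u\circ f^{-1}|\leq L_1|u|$ on $\U$. Second, if $y,y'\in\U$ satisfy $|u(y)-u(y')|\leq|s(y)-s(y')|$, then so do their preimages, and the difference of the $s$-coordinates grows by a factor at least $L_2$. It follows that
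$$|s(y)-s(y')|\leq|u(y)-u(y')|\qquad\text{for all } y,y'\in C_p.$$
In particular $u$ is injective on $C_p$.
\end{remark}

\begin{corollary}\label{cor:nodisc}
Let $M$ be a connected complex manifold. A holomorphic map $M\to K$ whose image contains a periodic point $p\in J^+$ is constant.
\end{corollary}

\begin{proof}
We may assume that $p$ is fixed. It is enough to treat a map $\varphi\colon\D\to K$ with $\varphi(0)=p$. Assume by contradiction that $\varphi(t)=p+t^mv+O(t^{m+1})$ with $v\neq0$. The maps $f^n\circ\varphi$, $n\in\Z$, are uniformly bounded, and so are their Taylor coefficients $Df(p)^nv$. Thus $v$ is an eigenvector for an eigenvalue of modulus $1$, and $\|Df(p)^nv\|=\|v\|$. By Cauchy's estimates Proposition \ref{prop:slow} applies, and gives $p\in\interior K^+$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:WinJ}
If $p\in J^+$ is a fixed point, then $W^{ss}(p)\subset J^+$.
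\end{corollary}

\begin{proof}
Otherwise $\interior K^+$ contains a disc $\varphi(t)=(t,s_0)$, written in adapted coordinates, with $s_0$ as small as we like. By \eqref{eq:u}, the derivative of $u\circ f^n\circ\varphi$ at $0$ is $\prod_{j<n}\lambda(1+O(|s_j|))$, where $s_j\to0$ exponentially fast. It is therefore bounded away from $0$. A limit of a subsequence of $(f^n\circ\varphi)$ is then a non-constant disc in $K$ through $p$, contradicting Corollary \ref{cor:nodisc}.
\end{proof}

\section{Limit maps and fixed points}\label{sec:limit}

This section is devoted to Theorem \ref{thm:structure}. Let $\Omega$ be a non-recurrent invariant Fatou component, and let $\Gamma$ be the set of its limit maps. The set $\Gamma$ is compact for locally uniform convergence, and every $h\in\Gamma$ satisfies
$$h\circ f=f\circ h,\qquad f^{\pm1}\circ h\in\Gamma,\qquad h(\Omega)\subset K\cap\partial\Omega\subset K\cap J^+.$$
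We recall that any two points of a domain in $\C^2$ lie on a holomorphic disc in that domain, defined near $\overline\D$.

\begin{lemma}\label{lem:hurwitz}
Let $h\in\Gamma$, and let $p\in J^+$ be a fixed point. If $h(\Omega)$ meets $W^{ss}(p)$, then $h(\Omega)\subset W^{ss}(p)$, and $\psi^{-1}\circ h$ is holomorphic.
\end{lemma}

\begin{proof}
Let $h=\lim f^{n_k}$ and $h(z_1)\in W^{ss}(p)$. Every limit of a subsequence of $(f^n\circ h)$ takes the value $p$ at $z_1$, and is constant by Corollary \ref{cor:nodisc}. Hence $f^n\circ h\to p$ locally uniformly. Let $V\Subset\Omega$ be a domain containing $z_1$, and take $n$ so large that $f^n(h(\overline V))\subset\interior\U$ and $u(f^n(h(z_1)))=0$. For large $k$ the function $u\circ f^{n+n_k}$ is defined on $V$, and it has no zeros by Corollary \ref{cor:WinJ}. By Hurwitz's theorem $u\circ f^n\circ h$ vanishes identically on $V$. Thus $f^n\circ h$ maps $V$ into the local strong stable manifold, which gives both claims.
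\end{proof}

\begin{lemma}\label{lem:poly}
Let $\Lambda\subset J^+$ be a compact set with $f(\Lambda)=\Lambda$. Assume that $\Lambda\cap W^{ss}(p)=\{p\}$ for every fixed point $p\in\Lambda$. If $x\in\Lambda$ is not fixed, then there exist $A,c>0$ such that
$$\|f^{n+1}(x)-f^n(x)\|\geq c\,n^{-A}\qquad\text{for all } n\geq1.$$
\end{lemma}

\begin{proof}
Let $p\in\Lambda$ be a fixed point. We claim that $|s|\leq|u|$ on $\Lambda$ near $p$. If not, there are points $y_k\in\Lambda$ which tend to $p$ and satisfy $|u|<|s|$. By Remark \ref{rem:cone} their backward orbits leave $\U$. Let $f^{-m_k}(y_k)$ be the last point before this happens. Then $m_k\to\infty$, and at this point $|s|\geq c$ and $|u|\leq r(L_1/L_2)^{m_k}$. In the limit we find a point of $\Lambda\cap W^{ss}(p)$ different from $p$, which proves the claim.

Therefore, on $\Lambda$ and in a small neighborhood of $p$, the function $|u|$ is comparable to the distance to $p$, and \eqref{eq:u} yields
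$$\frac1{|u\circ f|}\leq\frac1{|u|}+C.$$
An orbit which enters this neighborhood from outside does so at a definite distance from $p$. Hence the distance from $f^n(x)$ to the finite set ${\rm Fix}(f)$ is at least $c/n$. We conclude by the \L ojasiewicz inequality $\|f(y)-y\|\geq c\,{\rm dist}(y,{\rm Fix}(f))^A$, which holds on $K$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let $h\in\Gamma$ and $z\in\Omega$, and assume that $h(z)$ is not fixed. Let $\Lambda\subset J^+$ be a compact set with $h(z)\in\Lambda=f(\Lambda)$. Then there is a fixed point $p\in\Lambda$ such that $\Lambda\cap W^{ss}(p)\neq\{p\}$.
\end{lemma}

\begin{proof}
Let $\varphi\colon\D\to\Omega$ be a holomorphic disc through $\varphi(0)=z$ and $f(z)$. If the statement fails, then Lemma \ref{lem:poly} gives
$$\|f^n(h(f(z)))-f^n(h(z))\|\geq c\,n^{-A}.$$
So Proposition \ref{prop:slow} applies to $h\circ\varphi$, and $h(z)\in\interior K^+$. This contradicts $h(\Omega)\subset J^+$.
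\end{proof}

\begin{proposition}\label{prop:inout}
If $\Gamma$ contains a non-constant map, then there exist a fixed point $p\in\partial\Omega$ and non-constant maps $h_\pm\in\Gamma$ satisfying (1) and (2) of Theorem \ref{thm:structure}.
\end{proposition}

\begin{proof}
Choose $z_0\in\Omega$ such that $h(z_0)$ is not fixed for some $h\in\Gamma$, and let
$$\Lambda\coloneqq\{h(z_0):h\in\Gamma\}$$
be the $\omega$-limit set of $z_0$. By Lemma \ref{lem:dichotomy} there are a fixed point $p\in\Lambda$ and a map $h_+\in\Gamma$ with $h_+(z_0)\in W^{ss}(p)\smallsetminus\{p\}$. The map $h_+$ is non-constant, since $h_+(f(z_0))\neq h_+(z_0)$, and $h_+(\Omega)\subset W^{ss}(p)$ by Lemma \ref{lem:hurwitz}.

Choose $\U$ so small that it contains no other fixed point and does not contain $\Lambda$. The orbit of $z_0$ leaves $\U$ infinitely often, and it makes arbitrarily long stays in $\U$. Let $y$ be a limit of the last points of longer and longer stays. Then $y\in\Lambda\cap C_p$ and $f(y)\notin\interior\U$. Write $y=h_-(z_0)$ with $h_-\in\Gamma$. As $y$ is not fixed, $h_-$ is non-constant.

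Let $g\in\Gamma$ be a limit of a subsequence of $(f^{-n}\circ h_-)$. The closure $\Lambda'$ of the full orbit of $g(z_0)$ is an invariant subset of $\U$, and thus lies in $C_p$. Since $u$ is injective on $C_p$, we have $\Lambda'\cap W^{ss}(p)\subset\{p\}$. By Lemma \ref{lem:dichotomy} the point $g(z_0)$ is fixed, so it equals $p$. By Corollary \ref{cor:nodisc} we get $g\equiv p$.
\end{proof}

It remains to determine the eigenvalue $\lambda$. The next lemma, which will be needed again in Section \ref{sec:real}, belongs to the local theory of Ueda \cite{Ue} and Hakim \cite{Ha}. We prove it in the form that we use.

\begin{lemma}\label{lem:petal}
Let $F$ be an iterate of $f$, and let $p\in J^+$ be a fixed point of $F$ with eigenvalue $1$. Let $S\not\ni p$ be a compact connected set on which $F^{-n}\to p$ uniformly. Then
\begin{enumerate}
\item $u(F^{-n}(y))/u(F^{-n}(y'))\to1$ for all $y,y'\in S$, in suitable adapted coordinates,
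\item $S$ is contained in the image of an injective holomorphic map $\C\to K^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the other eigenvalue. Since $\mu\neq1$, there is a formal invariant curve $s=O(u^2)$. The restriction of $F$ to it is not the identity, because $p$ is an isolated fixed point. Subtracting from $s$ a Taylor polynomial of this curve and rescaling $u$, we obtain adapted coordinates in which, for some $\nu\geq1$,
$$F(u,s)=\Big(u+u^{\nu+1}+O\big(|u|^{\nu+2}+|us|\big),\ \mu s+O\big(|u|^{\nu+2}+|us|+|s|^2\big)\Big).$$
Near $p$, the inequality $|s|\leq|u|^{\nu+1}$ is preserved by $F$. The opposite strict inequality is preserved by $F^{-1}$, which then multiplies $|s|$ by a definite factor larger than $1$. Hence $|s|\leq|u|^{\nu+1}$ on the set $C_p$ associated with $F$. Wherever $|s|\leq|u|^{\nu+1}$ and $u\neq0$, the function $t\coloneqq-1/(\nu u^\nu)$ satisfies
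\begin{equation}\label{eq:fatou}
t\circ F=t+1+O\big(|t|^{-1/\nu}\big).
\end{equation}
For large $n$ we have $F^{-n}(S)\subset C_p\smallsetminus\{p\}$, so $t\circ F^{-n}=-n+o(n)$ uniformly on $S$. Since $S$ is connected, this proves (1).

Fix a large $R$. The set $\{\Re t<-R\}$ consists of $\nu$ disjoint petals in the $u$-plane, each mapped by $t$ biholomorphically onto a half-plane $H$. For large $n$ the set $F^{-n}(S)$ lies over one of them. Let $\mathcal F$ be the compact convex set of holomorphic functions $g$ on this petal with $|g(u)|\leq|u|^{\nu+1}$. By \eqref{eq:fatou} and Rouch\'e's theorem, the image under $F$ of the graph of $g\in\mathcal F$ contains exactly one point over each point of the petal. These points form the graph of a function $\mathcal Tg\in\mathcal F$, and $\mathcal T$ is continuous. By the Schauder--Tychonoff theorem there is a graph $\Sigma$ with $F^{-1}(\Sigma)\subset\Sigma$. Then $\Sigma\subset C_p$. As $u$ is injective on $C_p$, we get $F^{-n}(S)\subset\Sigma$ for large $n$.

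The increasing union of discs $W\coloneqq\bigcup_{n\geq0}F^n(\Sigma)$ is a simply connected non-compact Riemann surface, injectively immersed in $K^-$, and it contains $S$. Let $y\in\Sigma$. By \eqref{eq:fatou}, the hyperbolic distance in $H$ between $t(F^{-n}(y))$ and $t(F^{-n-1}(y))$ tends to $0$. So the Kobayashi pseudodistance of $W$ vanishes on the pair $y,F^{-1}(y)$, and $W$ is biholomorphic to $\C$.
\end{proof}

The following is a backward version of the snail lemma.

\begin{proposition}\label{prop:snail}
Let $p\in J^+$ be a fixed point with $|\lambda|=1$. If there is a non-constant $h\in\Gamma$ such that $f^{-n}\circ h\to p$ locally uniformly, then $\lambda=1$.
\end{proposition}

\begin{proof}
Let $\varphi\colon\overline\D\to\Omega$ be a holomorphic disc with $\varphi(0)=z$ and $\varphi(t_1)=f(z)$, where $t_1\in\D$. By Corollary \ref{cor:nodisc} the compact connected set $S\coloneqq h(\varphi(\overline\D))$ does not contain $p$. For large $n$ we have $f^{-n}(S)\subset C_p\smallsetminus\{p\}$, so the function
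$$k_n\coloneqq u\circ f^{-n}\circ h\circ\varphi$$
has no zeros. By \eqref{eq:u},
\begin{equation}\label{eq:ratio}
k_n(t_1)/k_n(0)\to\lambda,\qquad k_{n+1}(0)/k_n(0)\to\lambda^{-1}.
\end{equation}
If $\lambda^m=1$ for some $m\geq1$, then Lemma \ref{lem:petal}(1), applied to $F=f^m$, gives $\lambda=1$.

Assume by contradiction that $\lambda$ is not a root of unity. The non-constant map $h\circ\varphi$ takes each value at most $N$ times, for some $N$. The same is true of $k_n$, since $u$ is injective on $C_p$. Hence an $(N+1)$-th root of $k_n/k_n(0)$ omits $0$ and one of the $(N+1)$-th roots of unity. By Montel's theorem the family $(k_n/k_n(0))$ is normal, and by \eqref{eq:ratio} its limits are non-constant. So there is $\eta>0$ such that, for large $n$, the set $k_n(\D)$ contains the disc with center $k_n(0)$ and radius $\eta|k_n(0)|$.

Now $k_n(0)\to0$, and the powers of $\lambda$ are dense in the unit circle. By \eqref{eq:ratio} these discs cover a punctured neighborhood of $0$. Over it, $C_p$ is the graph of a Lipschitz function of $u$, and this graph lies in $\bigcup_nf^{-n}(S)\subset K$. The function is locally a composition of a holomorphic function with a branch of $k_n^{-1}$, away from the critical values of $k_n$. It is thus holomorphic, and it extends to $0$. We obtain a non-constant disc in $K$ through $p$, which contradicts Corollary \ref{cor:nodisc}.
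\end{proof}

For forward orbits we rely on the snail lemma of \cite{LP}, which does not use the bound $|\delta|<d^{-2}$.

\begin{theorem}[Lyubich--Peters]\label{thm:LPsnail}
If the iterates of a dissipative H\'enon map converge on an invariant Fatou component $\Omega$ to a fixed point $p\in\partial\Omega$, then $1$ is an eigenvalue at $p$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
By Theorem \ref{thm:BS} the component $\Omega$ is non-recurrent. Assume that all limit maps are constant. Then their values are fixed points, and $f^{n+1}-f^n\to0$ on $\Omega$. Since there are finitely many fixed points, $(f^n)$ converges to one of them, and $\Omega$ is a parabolic basin by Theorem \ref{thm:LPsnail}. As $\Omega$ is not ordinary, some limit map must be non-constant, and Propositions \ref{prop:inout} and \ref{prop:snail} give the result.
\end{proof}

\section{The multipliers}\label{sec:mult}

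We now deduce Theorem \ref{thm:jac}. The next lemma is a form of the Pommerenke--Levin--Yoccoz inequality, see \cite{Hu}. Inequalities of this kind were considered for H\'enon maps by Jin \cite{Ji}.

\begin{lemma}\label{lem:yoccoz}
Let $|\tau|>1$, and let $v\geq0$ be a continuous subharmonic function on $\C$, not identically zero, such that $v(\tau t)=d\,v(t)$. Assume that $v$ vanishes on a non-empty connected open set $U$ with $\tau U=U$. Let $B$ be the component of $\interior\{v=0\}$ which contains $U$. Then $B$ is simply connected, $\tau B=B$, and $0\notin B$. Moreover $\tau$ has a logarithm $a$ such that
$$|a-\log d|<\log d.$$
\end{lemma}

\begin{proof}
The domain $B$ is invariant because $U$ is, and it is simply connected by the maximum principle. If it contained $0$ it would be all of $\C$. So there is a branch of the logarithm on $B$, and $\log(\tau t)=\log t+a$ on $B$, where $e^a=\tau$. The quotient $B/\langle\tau\rangle$ is an annulus in the torus
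$$T\coloneqq\C^*/\langle\tau\rangle=\C/(2\pi i\Z+a\Z),$$
in the homotopy class of $a$. Choose a smooth simple closed curve $\gamma$ of this class in $B/\langle\tau\rangle$ which is not a geodesic of $T$. By Gr\"otzsch's inequality, the modulus $m$ of the annulus $T\smallsetminus\gamma$ satisfies
$$m<\frac{2\pi\,\Re a}{|a|^2}.$$
The preimage of $T\smallsetminus\gamma$ in $\C^*$ is biholomorphic to the strip $\{0<\Im z<m\}$, on which $\tau$ acts as a translation by $\pm1$. On this strip $v$ is $O(d^{|\Re z|})$, has boundary values $0$, and does not vanish identically. The Phragm\'en--Lindel\"of theorem gives $\log d\geq\pi/m$. Thus $|a|^2<2\,\Re a\,\log d$, which is the claim.
\end{proof}

\begin{proposition}\label{prop:mult}
Let $p$ be the fixed point given by Theorem \ref{thm:structure}, with eigenvalues $\lambda,\mu$. Then there are logarithms $a$ of $\lambda$ and $b$ of $1/\mu$ such that
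$$|a-\log d|\leq\log d,\qquad|b-\log d|<\log d.$$
\end{proposition}

\begin{proof}
The function $v\coloneqq G^-\circ\psi$ satisfies $v(t/\mu)=d\,v(t)$. It is not identically zero, for otherwise the entire curve $\psi$ would lie in the compact set $K$. By Lemma \ref{lem:hurwitz}, the set $U\coloneqq\psi^{-1}(h_+(\Omega))$ is the image of a non-constant holomorphic function on $\Omega$, so it is open and connected. It satisfies $\mu U=U$, and $v$ vanishes on it. Lemma \ref{lem:yoccoz} gives $b$.

If $\lambda=1$ we take $a=0$. Otherwise $p$ is a saddle, and $f^{-n}\circ h_-$ maps any compact subset of $\Omega$ into the local unstable manifold for large $n$. We then repeat the argument with $h_-$, with $G^+$, and with the linearizing parametrization of the unstable manifold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jac}]
Assume that some invariant Fatou component is not ordinary, and let $a,b$ be as in Proposition \ref{prop:mult}. Then $a-b$ is a logarithm of $\lambda\mu=\delta$. Hence $|\Log\delta|\leq|a-b|<2\log d$.
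\end{proof}

\section{The real plane}\label{sec:real}

In this section $f$ has real coefficients, and we prove Theorem \ref{thm:real}. We shall use the following case of Franks' version of Brouwer's lemma \cite[Proposition 1.3]{Fr}.

\begin{theorem}[Franks]\label{thm:franks}
Let $G$ be an orientation preserving homeomorphism of $\R^2$ with isolated fixed points. Assume that there is an open topological disc $V$ such that $G(V)\cap V=\varnothing$ and $G^n(V)\cap V\neq\varnothing$ for some $n>1$. Then $G$ has a fixed point of positive index.
\end{theorem}

\begin{definition}
A {\sl real strip} is an injective holomorphic map $\varphi\colon\{|\Im z|<w\}\to K\cap J^+$, where $w>0$, such that $\varphi(\R)\subset\R^2$ and $\varphi(z+1)=f(\varphi(z))$. Its {\sl backward limit set} $X$ is the set of accumulation points of $\varphi(x)$ as $x\to-\infty$ along $\R$.
\end{definition}

Let $\varphi$ be a real strip. Notice that $\varphi'$ is bounded on $\R$, that no point $\varphi(z)$ is periodic, and that $X$ is a compact connected subset of $J^+\cap\R^2$. Set $F\coloneqq f^2$, which preserves the orientation of $\R^2$.

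\begin{lemma}\label{lem:area}
For every $\eta>0$ there exists $\varepsilon>0$ with the following property. If $x<x'$ are real, $\|\varphi(x)-\varphi(x')\|<\varepsilon$, and the arc $\varphi([x,x'])$ forms a Jordan curve with the segment joining its endpoints, then this curve encloses an area less than $\eta$.
\end{lemma}

\begin{proof}
Let $\omega\coloneqq x_1\,dx_2$, where $(x_1,x_2)$ are the coordinates of $\R^2$. The form $f^*\omega-\delta\omega$ is closed, so $f^*\omega=\delta\omega+dP$ for a polynomial $P$. Thus
$$\int_{\varphi([x,x'])}\omega=\delta\int_{\varphi([x-1,x'-1])}\omega+P(f^{-1}(\varphi(x')))-P(f^{-1}(\varphi(x))).$$
We iterate this identity. Since $\varphi$ and $\varphi'$ are bounded on $\R$, the remaining integral term tends to $0$, and we obtain
$$\int_{\varphi([x,x'])}\omega=\Phi(\varphi(x'))-\Phi(\varphi(x)),\qquad\Phi\coloneqq\sum_{j\geq0}\delta^j\,P\circ f^{-j-1}.$$
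The function $\Phi$ is uniformly continuous on $K$, and the integral of $\omega$ on the segment is $O(\varepsilon)$. Green's formula concludes the proof.
\end{proof}

\begin{lemma}\label{lem:index}
Let $y\in X$ be a fixed point of $F$. Then $f(y)=y$, and the index of $F|_{\R^2}$ at $y$ is not positive.
\end{lemma}

\begin{proof}
We have $y=\chi(0)$, where $\chi$ is a limit of real translates of $\varphi$. By Corollary \ref{cor:nodisc} the map $\chi$ is constant, so $f(y)=\chi(1)=y$. The eigenvalues $\lambda,\mu$ of the real matrix $Df(y)$ have different moduli and are therefore real. So $DF(y)$ has eigenvalues $\lambda^2\geq1$ and $0<\mu^2<1$. If $\lambda^2>1$ the index is $-1$.

If $\lambda^2=1$, then by the reduction principle $F|_{\R^2}$ is locally topologically conjugate to the product of its restriction to a center manifold with a linear contraction. The index is positive only if $y$ attracts from both sides in the center manifold. In that case $y$ has arbitrarily small neighborhoods $N$ in $\R^2$ with $F(N)\subset N$. Each of them contains a point $\varphi(x)$ with $x<0$, and hence meets $\varphi([0,2])$. This is impossible, since $\varphi([0,2])$ is compact and does not contain $y$.
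\end{proof}

\begin{proposition}\label{prop:converge}
If $\varphi$ is a real strip, then $f^{-n}\circ\varphi$ converges locally uniformly to a real fixed point $q\in J^+$.
\end{proposition}

\begin{proof}
Let $Q$ be the finite set of real fixed points of $F$ which do not belong to $X$. Assume by contradiction that some $y\in X$ is not fixed by $F$. Choose $r>0$ and $x_*\in\R$ such that $y$ and $\varphi((-\infty,x_*])$ are at distance at least $2r$ from $Q$. Let $\varepsilon<r$ be given by Lemma \ref{lem:area} for $\eta=\pi r^2$. Let $V$ be an open round disc centered at $y$, of diameter less than $\varepsilon$, with $F(V)\cap V=\varnothing$.

Consider an arc of $\varphi((-\infty,x_*])$ which meets $\overline V$ exactly at its two endpoints. Together with the chord joining them it forms a Jordan curve. This curve is at distance at least $r$ from $Q$ and encloses an area less than $\pi r^2$, so it encloses no point of $Q$. A compact arc of the real-analytic curve $\varphi$ contains finitely many such excursions. It follows that every arc $\varphi([x,x'])$, with $x<x'\leq x_*$ and with endpoints in $V$, is homotopic in $\R^2\smallsetminus Q$, with fixed endpoints, to a path in $\overline V$.

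Since $y\in X$ and $\varphi$ is uniformly continuous on $\R$, the pigeonhole principle modulo $2$ gives $x\in\R$ and $n\geq1$ such that $x+2n\leq x_*$ and $\varphi(x),\varphi(x+2n)\in V$. The universal cover of $\R^2\smallsetminus Q$ is a plane. Lift $\varphi|_\R$ to a curve $\tilde\varphi$ in it, and lift $F$ to the homeomorphism $G$ such that $G\circ\tilde\varphi=\tilde\varphi(\cdot+2)$. By the previous paragraph, $\tilde\varphi(x)$ and $\tilde\varphi(x+2n)$ lie in the same lift $\tilde V$ of $V$. Thus $G^n(\tilde V)$ meets $\tilde V$, while $G(\tilde V)$ does not. By Theorem \ref{thm:franks}, $G$ has a fixed point of positive index. It projects to a fixed point of $F$ in $X$ with the same index, contradicting Lemma \ref{lem:index}.

Hence $X$ consists of fixed points of $F$. Being connected, it is a single point $q$, and $f(q)=q$. Every limit of a subsequence of $(f^{-n}\circ\varphi)$ equals $q$ on $\R$, and thus everywhere.
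\end{proof}

The last ingredient is Ushiki's observation \cite{Us} that entire maps admit no saddle connection. We give it in the following form.

\begin{lemma}\label{lem:ushiki}
Let $\psi\colon\C\to K^+$ and $\psi_1\colon\C\to K^-$ be injective holomorphic maps. Then $\psi^{-1}(\psi_1(\C))$ has empty interior.
\end{lemma}

\begin{proof}
Otherwise the closed analytic set $\{(t,t')\in\C^2:\psi(t)=\psi_1(t')\}$ is uncountable, so it has a one-dimensional irreducible component $Z$. Both projections are injective on $Z$. Hence $Z$ is the graph of a holomorphic function $g$ on a domain $D\subset\C$. Since $Z$ is closed, $g$ tends to infinity at each point $t_0\in\partial D\cap\C$. By Rad\'o's theorem, the function $1/g$, extended by $0$ outside $D$, is holomorphic near $t_0$. So $t_0$ is isolated in $\C\smallsetminus D$. It follows that $D$ is dense in $\C$. Since $\psi(D)\subset K^-$, we get $\psi(\C)\subset K$, which contradicts Liouville's theorem.
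\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $\Omega$ be a periodic Fatou component which is invariant under conjugation. Replacing $f$ with an iterate, we may assume that $f(\Omega)=\Omega$. Assume by contradiction that $\Omega$ is not ordinary, and let $p$ and $h_+$ be given by Theorem \ref{thm:structure}.

The map $h_+$ commutes with conjugation, so $h_+(\Omega)$ is invariant under conjugation. All its points converge to $p$, hence $p$ is real. The eigenvalue $\mu$ is then real, and the parametrization $\psi$ of $W^{ss}(p)$ can be chosen to commute with conjugation. Replacing $f$ with $f^2$, we may assume that $0<\mu<1$.

Let $B$ be the domain given by Lemma \ref{lem:yoccoz} for $v=G^-\circ\psi$ and $U=\psi^{-1}(h_+(\Omega))$. It is simply connected and symmetric with respect to $\R$, so $B\cap\R$ is a non-empty interval. This interval is invariant under multiplication by $\mu^{\pm1}$ and does not contain $0$. Changing $t$ to $-t$ if necessary, it is $(0,+\infty)$. By invariance $B$ contains a sector around this half-line. By Corollary \ref{cor:WinJ} we have $\psi(B)\subset K\cap J^+$. Thus for small $w>0$ the map
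$$\varphi(z)\coloneqq\psi(\mu^z),\qquad|\Im z|<w,$$
is a real strip. By Proposition \ref{prop:converge}, $f^{-n}\circ\varphi$ converges to a real fixed point $q\in J^+$.

Let $S$ be the image under $\varphi$ of a small closed disc. If $q$ is a saddle, then $S$ lies in its unstable manifold. Otherwise $q$ has an eigenvalue $\pm1$, and Lemma \ref{lem:petal}(2) applies to $f^2$. In both cases $S$ is contained in the image of an injective holomorphic map $\C\to K^-$. Since $\psi^{-1}(S)$ has non-empty interior, this contradicts Lemma \ref{lem:ushiki}. Hence $\Omega$ is ordinary.

Finally, let $\Omega$ be a periodic component which contains a real point $z$. Then $\Omega$ is invariant under conjugation, so it is ordinary, and we may again assume that $f(\Omega)=\Omega$. The $\omega$-limit set of $z$ lies in $\R^2$. If $\Omega$ were a rotation basin, this set would contain an invariant Jordan curve or the center of the rotation. The first case is impossible, since $f$ contracts the area of the region enclosed by the curve. The second is impossible too, since a real fixed point whose eigenvalues have different moduli has real eigenvalues. So $\Omega$ is an attracting or a parabolic basin, and the limit of the orbit of $z$ is real.
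\end{proof}

\begin{example}
The map $(x,y)\mapsto(1-ax^2+y,\,bx)$, with $a\neq0$, has degree $2$ and Jacobian $-b$. Theorem \ref{thm:LP} applies for $|b|<1/4$, which excludes H\'enon's value $b=0.3$. If $a$ and $b$ are real and $0<|b|<1$, then Theorem \ref{thm:real} classifies all periodic Fatou components which meet $\R^2$. If $a$ is complex, $0<|b|<1$ and $\Re b\geq0$, then Theorem \ref{thm:jac} classifies all invariant Fatou components.
\end{example}

The proof of Proposition \ref{prop:converge} uses the topology of the plane, and we do not know a substitute for it in $\C^2$. By Theorem \ref{thm:structure}, a negative answer to the following question would settle the remaining cases of Question \ref{q:main}.

\begin{question}
Let $f$ be a dissipative H\'enon map, and let $p\in J^+$ be a fixed point. Can $\psi^{-1}(K)$ contain a non-empty connected open set which is invariant under multiplication by the stable eigenvalue $\mu$?
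\end{question}

\end{document}
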